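\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hd}{\mathcal H^{d-1}}

\begin{document}

\title[Nodal sets of vibrating plates]{Yau's nodal set conjecture for vibrating plates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2010]{35P20, 35J40, 35B60, 74K20}

\keywords{nodal sets, Chladni figures, biharmonic operator, Carleman estimates, doubling index}

\begin{abstract}
We study the nodal sets of the vibration modes of a thin elastic plate, known as Chladni figures. The plate occupies a smooth bounded domain in $\R^d$, $d\ge2$, and its edge is clamped, simply supported, or free. The $(d-1)$-dimensional measure of the nodal set of a mode with large wavenumber $k$ is shown to lie between two positive constant multiples of $k$. This is the analogue of Yau's conjecture for plates. The boundary is not assumed to be analytic. Both bounds rest on the splitting of the biharmonic wave operator into the Helmholtz and modified Helmholtz operators.
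\end{abstract}

\maketitle

\section{Introduction}

The study of nodal sets goes back to Chladni, who observed that sand on a vibrating plate gathers along curves. Most of the mathematical theory, however, deals with membranes. Yau \cite{Y82} conjectured that the nodal set of a Laplace eigenfunction with eigenvalue $k^2$ has hypersurface measure comparable to $k$. Donnelly and Fefferman \cite{DF88} proved this on analytic manifolds. On smooth manifolds, Logunov obtained the lower bound \cite{L18b} and a polynomial upper bound \cite{L18a}. For Dirichlet eigenfunctions in Euclidean domains with nonanalytic boundary, the sharp upper bound is due to Logunov, Malinnikova, Nadirashvili, and Nazarov \cite{LMNN21}. A survey can be found in \cite{LM20}.

Here we return to plates. Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected open set with $C^\infty$ boundary and inward unit normal $\nu$. The displacement at the wavenumber $k>0$ satisfies
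\begin{equation}\label{eq:model}
\Delta^2u-k^4u=0\quad\text{in }\Omega,\qquad \mathcal B_1u=\mathcal B_2u=0\quad\text{on }\partial\Omega.
\end{equation}
Fix a Poisson ratio $\sigma\in(-\frac1{d-1},\frac12]$, which for $d=2$ is the whole physical range, and put
\[
\mathcal Mu=\sigma\Delta u+(1-\sigma)\nabla^2u(\nu,\nu),\qquad
\mathcal Vu=\partial_\nu\Delta u+(1-\sigma)\operatorname{div}_{\partial\Omega}(\nabla^2u\,\nu)_{\rm tan}.
\]
The pair $(\mathcal B_1,\mathcal B_2)$ is $(1,\partial_\nu)$ for a clamped plate, $(1,\mathcal M)$ for a simply supported plate, and $(\mathcal M,\mathcal V)$ for a free plate, as in Chladni's experiment. A \emph{mode} is a nonzero real solution $u\in C^\infty(\overline\Omega)$ of \eqref{eq:model}. Its nodal set is $Z_u=\{x\in\Omega:u(x)=0\}$.

If the boundary is analytic, the upper bound $\Hd(Z_u)\le Ck$ is known (cf. \cite{K95,LZ22}); we refer to \cite{TY22} for piecewise analytic boundaries and to \cite{Z19} for bi-Laplace equations on closed manifolds. The lower bound meets an obstacle that is absent for membranes, whose nodal sets intersect every ball of radius $C/k$ in the domain. Enciso and Greilhuber \cite{EG} showed that small deformations of the disk have clamped modes of arbitrarily high frequency with no zeros in a disk of fixed radius. To the best of our knowledge, the lower bound of order $k$ has been open even for analytic domains, and the upper bound has been open for general smooth domains.

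We prove both bounds (cf. Theorems \ref{tm:lower} and \ref{tm:upper}). The lower bound already holds in any collar of the boundary. Write $t(x)=\operatorname{dist}(x,\partial\Omega)$ and $\Omega^\delta=\{x\in\Omega:t(x)<\delta\}$.

\begin{theorem}\label{tm:main}
Let the plate be clamped, simply supported, or free. There is a constant $C$ such that every mode satisfies
\[
\Hd(Z_u)\le Ck.
\]
Moreover, for every $\delta>0$ there are $c_\delta,k_\delta>0$ such that every mode with $k\ge k_\delta$ satisfies
\[
\Hd(Z_u\cap\Omega^\delta)\ge c_\delta k.
\]
\end{theorem}

The starting point is the idea used by Li and Wang \cite{LW22} for an inverse random source problem. They split a biharmonic wave into a Helmholtz wave and a modified Helmholtz wave, and discard the latter because it is exponentially small in $k$ away from the source. For a mode, the boundary plays the role of the source; the splitting of clamped modes is also discussed in \cite{Ley,LM20}. The new difficulty is that the Helmholtz part may be exponentially small as well, so two exponential rates have to be compared. This is done by a boundary Carleman estimate derived from the same factorization. That estimate also shows that the doubling index is almost monotone up to the boundary, which replaces the frequency function of second order equations. The counting of zeros then follows ideas of \cite{DF88} for the lower bound and of \cite{L18a,LMNN21} for the upper bound.

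Section \ref{sec:pre} collects the properties of the boundary conditions and of the splitting. Section \ref{sec:uc} contains the Carleman estimate and its consequences. The lower and upper bounds are proved in Sections \ref{sec:lower} and \ref{sec:upper}, respectively. Some remaining questions are listed in Section \ref{sec:con}.

\section{Preliminaries}\label{sec:pre}

This section examines the boundary conditions at complex tangential frequencies and the two parts of a mode. Constants may depend on $\Omega$, $\sigma$, and the boundary conditions, but not on the mode.

\subsection{The boundary conditions}

Let $s$ denote the normal variable, and replace the tangential Laplacian by $-q$. The principal parts of the three pairs of boundary conditions become
\begin{equation}\label{eq:frozen}
Y=Y'=0,\qquad Y=Y''-\sigma qY=0,\qquad Y''-\sigma qY=Y'''-(2-\sigma)qY'=0
\end{equation}
at $s=0$.

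\begin{lemma}\label{lm:ode}
Assume that either {\rm(a)} $\kappa=0$, $\theta>0$, $q\in\mathbb C$, or {\rm(b)} $\kappa=1$, $\theta=\frac12$, $q\ge0$. Let $Y$ solve $(\partial_s^2-q)^2Y=\kappa^4Y$ and satisfy one of the pairs \eqref{eq:frozen}. If $e^{\theta s}Y$ is polynomially bounded for $s\ge0$, then $Y=0$.
\end{lemma}

\begin{proof}
Suppose that $Y\ne0$. Let $a=\sqrt{q-\kappa^2}$ and $b=\sqrt{q+\kappa^2}$ have nonnegative real parts. Only exponents with real part at most $-\theta$ occur in $Y$. Hence $\Re(a+b)\ge\theta$ and
\[
Y''+(a+b)Y'+abY=0.
\]
Each of the first two pairs now gives $Y(0)=Y'(0)=0$, a contradiction. Since $a^2+b^2=2q$, the third pair reads
\[
(a+b)Y'(0)+(ab+\sigma q)Y(0)=0,\qquad (ab+\sigma q)Y'(0)+(a+b)abY(0)=0.
\]
The determinant of this system is $(ab)^2+2(1-\sigma)abq-\sigma^2q^2$.

In case (a), $ab=q\ne0$, and the determinant is $(1-\sigma)(3+\sigma)q^2\neq0$. In case (b) with $\Re a\ge\frac12$, we have $q\ge\frac54$ and $ab=\sqrt{q^2-1}\ge\frac35q$. The determinant is then at least $(\frac9{25}+\frac65(1-\sigma)-\sigma^2)q^2$, which is positive for $-1\le\sigma\le\frac12$. In case (b) with $\Re a<\frac12$, $Y$ is a multiple of $e^{-bs}$, and the first boundary condition fails because $b^2-\sigma q=1+(1-\sigma)q>0$.
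\end{proof}

Case (a) with $q>0$ and $\theta=\sqrt q$ is the complementing condition, so the elliptic estimates of \cite{ADN59} apply. Iterating them shows that, for concentric balls $B'\Subset B$ and any $m$, every mode satisfies
\begin{equation}\label{eq:reg}
\|u\|_{C^m(B'\cap\overline\Omega)}\le C(1+k)^C\|u\|_{L^2(B\cap\Omega)}.
\end{equation}
The constant is uniform over families of domains whose boundaries are bounded in $C^\infty$ as local graphs.

\subsection{The operator splitting}

Since $\Delta^2-k^4=(\Delta+k^2)(\Delta-k^2)$, a mode can be written as
\begin{equation}\label{eq:split}
u=v+w,\qquad v=\frac{k^2u-\Delta u}{2k^2},\qquad w=\frac{k^2u+\Delta u}{2k^2},
\end{equation}
where $\Delta v+k^2v=0$ and $\Delta w-k^2w=0$. We recall the mean value formula: if $\Delta f=\zeta^2f$ in $B(x,r)$, then the mean of $f$ over $\partial B(x,r)$ equals $f(x)$ times the mean of $e^{\zeta r\omega_1}$ over $\omega\in\mathbb S^{d-1}$.

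\begin{lemma}\label{lm:decay}
For $x\in\Omega$, it holds that $|w(x)|\le Ce^{-\frac78kt(x)}\max_{\partial\Omega}|w|$.
\end{lemma}

\begin{proof}
The maximum principle gives $|w|\le\max_{\partial\Omega}|w|$. Apply the mean value formula with $\zeta=k$ and $r=t(x)$, and note that the cap $\{\omega_1\ge\frac78\}$ has positive measure.
\end{proof}

\begin{lemma}\label{lm:hol}
There are $c_1\in(0,1)$ and $C$, depending only on $d$, such that a bounded solution of $\Delta^2f=k^4f$ in $B(x,R)$ extends holomorphically to $\{z\in\mathbb C^d:|z-x|<c_1R\}$, where it is bounded by $Ce^{kR}\sup_{B(x,R)}|f|$.
\end{lemma}

\begin{proof}
The function $f(x)\exp(e^{{\rm i}\pi/4}ks)$ is annihilated by the homogeneous elliptic operator $\Delta^2+\partial_s^4$. The claim follows by scaling from the interior analyticity estimates for this operator (cf. \cite{H63}).
\end{proof}

\section{Unique continuation at the boundary}\label{sec:uc}

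The aim of this section is to bound the rate at which a mode can decay near the boundary. We argue by compactness in the following setting.

\begin{assumption}\label{as:seq}
Either $\Omega_j=\Omega_\infty=\Omega$ for all $j$, or $\Omega_j=(\Omega-x_j)/\rho_j$ with $x_j\in\overline\Omega$ and $\rho_j\to0$. In the second case, $\Omega_j$ converges to $\Omega_\infty$, which is $\R^d$ or a half-space, and the boundaries converge locally in $C^\infty$. The positive numbers $h_j,k_j$ satisfy $h_j\to0$ and $h_jk_j\to\kappa\in\{0,1\}$.
\end{assumption}

The convergence of the rescaled domains always holds along a subsequence. A mode of $\Omega$ with wavenumber $k$ rescales to a mode of $(\Omega-x_j)/\rho_j$ with wavenumber $k\rho_j$.

\subsection{The Carleman estimate}

\begin{definition}
A smooth real function $\varphi$ is \emph{admissible} at $x_0\in\overline{\Omega}_\infty$ if the following hold at $x_0$. First, $\nabla\varphi\ne0$ and
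\begin{equation}\label{eq:sub}
\nabla^2\varphi(\xi,\xi)+\nabla^2\varphi(\nabla\varphi,\nabla\varphi)>0\quad\text{whenever}\quad\xi\perp\nabla\varphi,\quad|\xi|^2=|\nabla\varphi|^2\pm\kappa^2.
\end{equation}
Second, if $x_0\in\partial\Omega_\infty$, then either $\kappa=0$ and $\partial_\nu\varphi>0$, or $\kappa=1$ and $\nabla\varphi=\frac12\nu$.
\end{definition}

Write $h=h_j$, let $m_i$ be the order of $\mathcal B_i$, and define on $\Omega_j$
\[
P=h^4e^{\varphi/h}(\Delta^2-k_j^4)e^{-\varphi/h},\qquad \mathcal B_i^\varphi=h^{m_i}e^{\varphi/h}\mathcal B_ie^{-\varphi/h}.
\]
We denote by $\|\cdot\|_s$ and $|\cdot|_s$ the semiclassical Sobolev norms in the domain and on the boundary, in which each derivative carries a factor $h$. We use the standard semiclassical calculus (cf. \cite{Zw12}). Put
\[
\mathcal R(U)=\|PU\|_0+|\mathcal B_1^\varphi U|_{7/2-m_1}+|\mathcal B_2^\varphi U|_{7/2-m_2}.
\]
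Boundary Carleman estimates for plates were proved in \cite{LR20,LZ23}, and the separation of roots used below is standard (cf. \cite{BL15}). We give a proof since we need weights whose gradient may be almost tangent to the boundary, as well as uniformity in $j$.

\begin{theorem}\label{tm:carleman}
Let Assumption \ref{as:seq} hold and let $\varphi$ be admissible at $x_0$. There are a neighborhood $O$ of $x_0$ and a constant $C$ such that
\[
h\|U\|_0\le C\mathcal R(U)
\]
for all large $j$ and all $U\in C^\infty(\overline\Omega_j)$ supported in $O$.
\end{theorem}

\begin{proof}
(i) \emph{The interior estimate.} We have $P=P_+P_-$ with $P_\pm=-h^2e^{\varphi/h}(\Delta\pm k_j^2)e^{-\varphi/h}$. Write $P_\pm=S+{\rm i}T$, where $S,T$ are symmetric with principal symbols
\[
p_1=|\xi|^2-|\nabla\varphi|^2\mp(hk_j)^2,\qquad p_2=2\xi\cdot\nabla\varphi.
\]
The bracket $\{p_1,p_2\}$ is four times the expression in \eqref{eq:sub}. Hence, for a large fixed $\Lambda$, we have $\Lambda(p_1^2+p_2^2)+\{p_1,p_2\}\ge c(1+|\xi|)^4$ near $x_0$, uniformly for large $j$. G\aa rding's inequality gives H\"ormander's estimate
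\[
\|P_\pm W\|_0^2\ge\big\langle\big(h\Lambda(S^2+T^2)+{\rm i}[S,T]\big)W,W\big\rangle\ge ch\|W\|_0^2
\]
for $W$ on $\R^d$ supported near $x_0$. Applying it to both factors, we get
\begin{equation}\label{eq:int}
h\|W\|_0\le C\|PW\|_0
\end{equation}
for $W\in H^4(\R^d)$ supported near $x_0$. This proves the theorem if $x_0\in\Omega_\infty$.

(ii) \emph{Reduction to the traces.} Let $x_0\in\partial\Omega_\infty$. Take boundary normal coordinates $(y,t)$ for $\Omega_j$ which converge in $C^\infty$, with $x_0$ as the limiting origin and with the limiting metric Euclidean there. Modify the tangential metric, $\varphi$, and the lower order coefficients away from the origin, so that they are defined for all $y\in\R^{d-1}$, $t\ge0$, and are constant outside a compact set. The tangential metric is kept uniformly positive, so the complementing condition persists.

Multiply the $H^4$ estimate of \cite{ADN59} by $h^4$. The terms created by the conjugation are bounded by $C\|U\|_3$ and are removed by interpolation. Thus, for all $U\in H^4(\R^d_+)$,
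\begin{equation}\label{eq:adn}
\|U\|_4\le C\Big(\|PU\|_0+h^{1/2}\sum_{i=1}^2|\mathcal B_i^\varphi U|_{7/2-m_i}+\|U\|_0\Big).
\end{equation}
Let $\mathbf U=((h\partial_t)^lU)_{l=0}^3$ and
\[
\operatorname{Tr}(U)=h^{1/2}\sum_{l=0}^3\big|(h\partial_t)^lU(\cdot,0)\big|_{7/2-l}.
\]
The trace theorem gives $\operatorname{Tr}(U)\le C\|U\|_4$. We claim that, if $O$ is small,
\begin{equation}\label{eq:trace}
\operatorname{Tr}(U)\le C\big(\mathcal R(U)+h^2\|U\|_4\big).
\end{equation}
Assume this for the moment. Choose $U_0$ supported near $x_0$, with the same four traces as $U$ and with $\|U_0\|_4\le C\operatorname{Tr}(U)$. The zero extension of $U-U_0$ belongs to $H^4$. By \eqref{eq:int}--\eqref{eq:trace},
\[
h\|U\|_4\le C\big(\mathcal R(U)+\operatorname{Tr}(U)\big)\le C\mathcal R(U)+Ch^2\|U\|_4,
\]
and the theorem follows for small $h$. It remains to prove \eqref{eq:trace}.

(iii) \emph{High tangential frequencies.} Let $\beta_0(\eta),\beta_1(\eta)$ be smooth, vanish for $|\eta|\le L$, and equal one for $|\eta|\ge2L$, with $\beta_1=1$ near $\operatorname{supp}\beta_0$. We use the same letters for the multipliers $\beta_i(hD_y)$. Apply \eqref{eq:adn} to $\beta_iU$. For a large fixed $L$, the last term is absorbed by the left-hand side. The commutators with $\beta_i$ gain a factor $h$, and those with $\beta_0$ are $O(h^\infty)$ on $(1-\beta_1)U$. Therefore
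\[
\|\beta_1U\|_4\le C\big(\mathcal R(U)+h\|U\|_4\big),\qquad
\|\beta_0U\|_4\le C\big(\mathcal R(U)+h\|\beta_1U\|_4+h^2\|U\|_4\big).
\]
So $\operatorname{Tr}(\beta_0U)$ is bounded by the right-hand side of \eqref{eq:trace}.

(iv) \emph{Bounded tangential frequencies.} We have
\[
h\partial_t\mathbf U=\mathcal A\mathbf U+(0,0,0,PU)^\top,
\]
where $\mathcal A$ is a matrix of tangential differential operators with symbol $A+hA_1+O(h^2)$. Here $hk_j$ is treated as a parameter. Fix $|\eta_0|\le2L$, and let $A_\infty$ be the limit of $A$ at $(y,t,\eta)=(0,0,\eta_0)$. It is the companion matrix of the equation satisfied by $e^{\theta s}Y$, where $(\partial_s^2-q)^2Y=\kappa^4Y$ and
\[
\theta=\partial_\nu\varphi(x_0),\qquad q=(\eta_0+{\rm i}\nabla_y\varphi(x_0))\cdot(\eta_0+{\rm i}\nabla_y\varphi(x_0)).
\]

Choose $\mu>0$ such that no eigenvalue of $A_\infty$ has real part in $(0,4\mu)$. In the formulas for symbols below, $A$, its derivatives, and $A_1$ are evaluated at $t=0$. For $(y,\eta)$ near $(0,\eta_0)$ and large $j$, the spectrum of $A$ is enclosed by fixed contours in $\{\Re\lambda<\mu\}$ and $\{\Re\lambda>3\mu\}$. Let $\Pi$ be the Riesz projection for the second part. For $s\ge0$,
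\[
\Pi e^{-sA}=O(e^{-3\mu s}),\qquad (1-\Pi)e^{sA}=O(e^{\mu s}),
\]
together with all derivatives in $(y,\eta)$.

Take a cutoff $\chi(y,\eta)$ supported in this neighborhood and equal to one near $(0,\eta_0)$. Set
\begin{gather*}
e_0=\chi\Pi e^{-sA},\qquad f=-se_0\partial_tA-e_0A_1+{\rm i}\,\partial_\eta e_0\cdot\partial_yA,\\
e_1(s)=\int_0^sf(s')\Pi e^{(s'-s)A}ds'-\int_s^\infty f(s')(1-\Pi)e^{(s'-s)A}ds'.
\end{gather*}
These symbols and their derivatives are $O(e^{-2\mu s})$. They satisfy $\partial_se_0+e_0A=0$ and $\partial_se_1+e_1A=f$. By the composition formula and Taylor's formula in $t=hs$, the operator $E(t)=(e_0+he_1)(t/h,y,hD_y)$ obeys
\[
\|h\partial_tE+E\mathcal A\|_{L^2\to L^2}\le Ch^2e^{-\mu t/h}.
\]
Integrating $\partial_t(E\mathbf U)$ over $t>0$ and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:E}
h^{1/2}|E(0)\mathbf U(0)|_0\le C\big(\|PU\|_0+h^2\|U\|_4\big).
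\end{equation}

The operators $E(0),\mathcal B_1^\varphi,\mathcal B_2^\varphi$ form a $6\times4$ tangential system acting on $\mathbf U(0)$. Consider a vector in the kernel of its limiting principal symbol at $(0,\eta_0)$. Being annihilated by $\Pi$, it is the Cauchy data of a polynomially bounded $e^{\theta s}Y$, and $Y$ satisfies the relevant pair in \eqref{eq:frozen}. By admissibility and Lemma \ref{lm:ode}, the vector is zero. Hence the principal symbol is uniformly injective near $(0,\eta_0)$ for large $j$, and the system has a microlocal left parametrix there. In view of \eqref{eq:E},
\[
h^{1/2}|\chi'(y,hD_y)\mathbf U(0)|_4\le C\big(\mathcal R(U)+h^2\|U\|_4\big)
\]
for symbols $\chi'$ supported close to $(0,\eta_0)$. Finitely many such neighborhoods cover $\{0\}\times\{|\eta|\le2L\}$. If $O$ is small, a partition of unity gives the same bound for $\operatorname{Tr}((1-\beta_0)U)$. Together with (iii), this proves \eqref{eq:trace}.
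\end{proof}

\subsection{The limiting profile}

Let Assumption \ref{as:seq} hold. Let $u_j$ be modes of $\Omega_j$ with wavenumbers $k_j$, extended by zero, and suppose that $|u_j|\le1$ on an open set $G\subset\R^d$. Pass to a subsequence along which $h_j\log\sup_B|u_j|$ converges in $[-\infty,0]$ for every ball $B\subset G$ with rational center and radius. The \emph{profile} $\psi(x)$ is the infimum of these limits over the balls containing $x$. It is upper semicontinuous and nonpositive on $G$, and equals $-\infty$ outside $\overline\Omega_\infty$. For open $O\subset G$ and compact $K\subset G$, the definition gives
\begin{equation}\label{eq:profile}
\sup_O\psi\le\liminf_{j\to\infty}h_j\log\sup_O|u_j|,\qquad
\limsup_{j\to\infty}h_j\log\sup_K|u_j|\le\max_K\psi.
\end{equation}

\begin{lemma}\label{lm:touch}
If $\psi(x_0)>-\infty$ and $\varphi$ is admissible at $x_0$, then $\psi+\varphi$ does not have a local maximum at $x_0$.
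\end{lemma}

\begin{proof}
Suppose that it does. Subtracting $|x-x_0|^4$ and a constant from $\varphi$, we may assume that the maximum is strict and equals zero. Let $\chi$ be a cutoff with small support which equals one near $x_0$. Then $\psi+\varphi$ has a negative maximum on $K=\operatorname{supp}\nabla\chi$. Cover $K$ by small balls and use \eqref{eq:profile}, \eqref{eq:reg}, and $k_j=O(1/h)$. This gives $e^{\varphi/h}|\partial^\alpha u_j|\le e^{-c/h}$ on $K\cap\overline\Omega_j$ for $|\alpha|\le4$ and large $j$.

For $U=e^{\varphi/h}\chi u_j$, only derivatives of $\chi$ contribute to $\mathcal R(U)$. Theorem \ref{tm:carleman} therefore yields $\|U\|_0\le e^{-c'/h}$ with $c'>0$. Applying \eqref{eq:reg} and \eqref{eq:profile} on a small ball about $x_0$, we find $\psi(x_0)+\varphi(x_0)\le-c'/2$, a contradiction.
\end{proof}

\begin{lemma}\label{lm:profile}
Let $m(x,r)=\max_{\overline B(x,r)}\psi$.
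\begin{itemize}
\item[(i)] Let $\kappa=0$, $x\in\overline\Omega_\infty$, $0<r_1<r_2<r_3$, and $\overline B(x,r_3)\subset G$. If $\overline B(x,r_3)\subset\Omega_\infty$ or if $\Omega_\infty$ is a half-space, then
\[
m(x,r_2)\le\alpha\, m(x,r_1)+(1-\alpha)\,m(x,r_3),\qquad\alpha=\frac{\log(r_3/r_2)}{\log(r_3/r_1)}.
\]
\item[(ii)] Let $\kappa=0$, let $\Omega_\infty$ be a half-space with $0\in\partial\Omega_\infty$, and let $\overline B(0,r)\subset G$. If $\psi\le-1$ on $\partial\Omega_\infty\cap\overline B(0,r)$, then $m(0,r/8)\le-\frac12$.
\item[(iii)] Let $\Omega_j=\Omega$, $G=\R^d$, and $m_*=\max_{\partial\Omega}\psi>-\infty$. Then every collar $\Omega^\delta$ contains a point $x$ with $\psi(x)>m_*-\frac34t(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) First let $x\in\Omega_\infty$. Take real numbers $M_1<M_3$ with $M_i\ge m(x,r_i)$. Put $s_i=\log r_i$, let $g$ be affine with $g(s_1)=M_1$ and $g(s_3)=M_3$, and set
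\[
g_\epsilon(s)=g(s)+\epsilon(s-s_1)(s_3-s),\qquad\varphi(z)=-g_\epsilon(\log|z-x|).
\]
For small $\epsilon>0$, we have $g_\epsilon'>0$ on $[s_1,s_3]$. The expression in \eqref{eq:sub} equals $2\epsilon|\nabla\varphi|^2/|z-x|^2>0$. On the boundary of a half-space containing $x$, we have $\nu\cdot(z-x)<0$ and hence $\partial_\nu\varphi>0$. Thus $\varphi$ is admissible at every point of $\overline\Omega_\infty$ in the annulus $r_1\le|z-x|\le r_3$.

On the two spheres, $\psi+\varphi\le0$. By Lemma \ref{lm:touch}, the same holds in the annulus. Letting $\epsilon\to0$ gives $m(x,r_2)\le g(s_2)$, and then we let $M_i\downarrow m(x,r_i)$. If $x\in\partial\Omega_\infty$, use the center $x+\epsilon\nu$ and the radii $r_1-\epsilon$, $r_2+\epsilon$, $r_3-\epsilon$, and let $\epsilon\to0$.

(ii) Use the same weight with $x=-r\nu$, $r_1=r$, $r_3=\sqrt2r$, $M_1=-1$, and $M_3=0$. The set $\overline\Omega_\infty\cap\overline B(x,\sqrt2r)$ lies in $\overline B(0,r)$. We have $\psi+\varphi\le0$ on its whole boundary, and hence inside by Lemma \ref{lm:touch}. Let $\epsilon\to0$. For $|z|\le r/8$, we have $|z-x|\le2^{1/4}r$, which gives $\psi(z)\le-\frac12$.

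(iii) Let $x_0\in\partial\Omega$ satisfy $\psi(x_0)=m_*$. Extend $t$ as the signed distance and take $\varphi=\frac12t+\Lambda t^2$. At $x_0$, the expression in \eqref{eq:sub} is at least $\frac12\Lambda-\frac58|\nabla^2t|$. So $\varphi$ is admissible for large $\Lambda$, for either value of $\kappa$. If the assertion fails, then $\psi+\varphi\le m_*-\frac14t+\Lambda t^2\le m_*$ near $x_0$ in $\overline\Omega$. This contradicts Lemma \ref{lm:touch}.
\end{proof}

\subsection{The doubling index}

For a mode $u$ of $\Omega$ and $x\in\overline\Omega$, define
\[
M(x,r)=\log\sup_{B(x,r)\cap\Omega}|u|,\qquad N(x,r)=M(x,2r)-M(x,r).
\]
These numbers are finite since $u$ is analytic in $\Omega$.

\begin{theorem}\label{tm:doubling}
The following statements hold for all modes.
\begin{itemize}
\item[(i)] For $r>0$, there is $C_r$ such that $M(x,r)\ge\log\|u\|_\infty-C_r(1+k)$ for all $x\in\overline\Omega$.
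\item[(ii)] For $\epsilon>0$, there are $\rho_\epsilon,C_\epsilon>0$ such that
\[
N(x,\rho)\le(1+\epsilon)N(x,2\rho)+C_\epsilon(1+k\rho),\qquad x\in\overline\Omega,\quad\rho\le\rho_\epsilon.
\]
\item[(iii)] For $\delta>0$, there are $\rho_\delta',C_\delta'>0$ with the following property. Let $x\in\partial\Omega$, $\rho\le\rho_\delta'$, $M^*\ge M(x,\rho)$, and $S\ge C_\delta'(1+k\rho)$. If $M(z,\delta\rho)\le M^*-S$ for all $z\in\partial\Omega\cap B(x,\rho)$, then $M(x,\rho/16)\le M^*-S/3$.
\end{itemize}
\end{theorem}

\begin{proof}
In each case we take a sequence of counterexamples $u_j$ with wavenumbers $k_j$.

(i) Suppose that $\|u_j\|_\infty=1$ and $M(x_j,r)\le-j^2(1+k_j)$, where $x_j$ converges. Take $\Omega_j=\Omega$, $G=\R^d$, and $1/h_j=j(1+k_j)$, so that $\kappa=0$. The profile is $-\infty$ on a ball in $\Omega$. By Lemma \ref{lm:profile} (i) and connectedness, it is $-\infty$ in all of $\Omega$. Since $\max_{\overline\Omega}\psi=0$ by \eqref{eq:profile}, we get $m_*=0$. This contradicts Lemma \ref{lm:profile} (iii).

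(ii) Suppose that $\rho_j\to0$ and $N(x_j,\rho_j)>(1+\epsilon)N(x_j,2\rho_j)+j(1+k_j\rho_j)$. Normalize so that $M(x_j,4\rho_j)=0$, rescale by $\rho_j$, and take $G=B(0,4)$ and
\[
1/h_j=N(x_j,\rho_j)+N(x_j,2\rho_j).
\]
The rescaled wavenumbers are $k_j\rho_j$, so $\kappa=0$. By \eqref{eq:profile}, $\psi\le-1$ on $B(0,1)$ and $m(0,2)\ge-1/(2+\epsilon)$. However, Lemma \ref{lm:profile} (i) with $r_1\uparrow1$ and $r_3\uparrow4$ gives $m(0,2)\le-\frac12$.

(iii) Take counterexamples with $\rho_j\to0$, $S_j\ge j(1+k_j\rho_j)$, and $M^*=0$. Rescale by $\rho_j$, and let $G=B(0,1)$ and $h_j=1/S_j$. Then $\kappa=0$, $\psi\le-1$ on $\partial\Omega_\infty\cap G$, and $m(0,\frac1{16})\ge-\frac13$. This contradicts Lemma \ref{lm:profile} (ii) with $r=\frac12$.
\end{proof}

\section{The lower bound}\label{sec:lower}

We first show that one interior point at which the Helmholtz part dominates exponentially produces a nodal set of measure at least $ck$. We then find such a point.

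Two classical facts on a nonzero real polynomial $F$ of one variable and of degree at most $n$ are needed (cf. \cite[Chapter 5]{BE95}). The Remez inequality implies that, if $|F|\le1$ on $[-1,1]$ outside a set of length $s\le1$, then
\begin{equation}\label{eq:remez}
\max_{[-1,1]}|F|\le T_n\Big(\frac{2+s}{2-s}\Big)\le e^{2n\sqrt s},
\end{equation}
where $T_n$ is the Chebyshev polynomial. Next, $F'/(\pi F)$ is the Hilbert transform of a positive measure of mass at most $n$. The weak type $(1,1)$ inequality thus gives an absolute constant $C_0$ such that
\begin{equation}\label{eq:weak}
|\{x\in\R:|F'(x)/F(x)|>\lambda\}|\le C_0n/\lambda,\qquad\lambda>0.
\end{equation}
The following lemma, and its use through successive averages, are adapted from \cite{DF88}.

\begin{lemma}\label{lm:poly}
Let $s,\tau>0$. For all $x\in\R$ outside a set of length at most $4s$,
\[
\max_{|y|\le\tau}|F(x+y)|\le|F(x)|\exp\big(C_0n\tau/s+(n\tau/s)^2\big).
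\]
\end{lemma}

\begin{proof}
Let $a_i$ be the roots of $F$. Since $\log|1+\zeta|\le\Re\zeta+\frac12|\zeta|^2$, we have for $|y|\le\tau$
\[
\log\Big|\frac{F(x+y)}{F(x)}\Big|\le\tau\Big|\frac{F'(x)}{F(x)}\Big|+\frac{\tau^2}2\sum_i\frac1{|x-a_i|^2}.
\]
By \eqref{eq:weak}, $|F'/F|\le C_0n/s$ outside a set of length $s$. The intervals $|x-\Re a_i|<s/n$ have total length at most $2s$. Over their complement, the last sum has integral at most $2n^2/s$. Hence it is at most $2n^2/s^2$ outside a further set of length $s$.
\end{proof}

\begin{lemma}\label{lm:local}
Let $R,b>0$ and $0<\epsilon\le1$. There are $c,k_0>0$ such that the following holds for $k\ge k_0$. Let $v,w$ be real continuous functions in $B(0,R)$ with
\[
\Delta v+k^2v=0,\qquad v(0)=1,\qquad|v|\le e^{bk},\qquad|w|\le e^{-2\epsilon k}.
\]
Then the zero set $Z$ of $v+w$ satisfies $\Hd(Z)\ge ck$.
\end{lemma}

\begin{proof}
All constants in this proof depend only on $d,R,b,\epsilon$. Let $r=c_1R/4$. By Lemma \ref{lm:hol} and Cauchy's estimates, a Taylor polynomial $p$ of $v$ of degree $n\le Ck$ satisfies
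\[
p(0)=1,\qquad|v-p|\le e^{-2k}\quad\text{in }B(0,2r).
\]
Let $E=\{x\in B(0,r):|p(x)|>e^{-\epsilon k}\}$. If $E$ meets a diameter of $B(0,r)$ in a set of length $sr$ with $s\le1$, then \eqref{eq:remez} gives $\epsilon k\le2n\sqrt s$. Thus $E$ meets every diameter in a set of length bounded below. Integration in polar coordinates gives $|E|\ge c_0>0$.

Let $\mathcal J(\varrho)$ be the mean of $e^{{\rm i}\varrho\omega_1}$ over $\mathbb S^{d-1}$. It is a positive multiple of $\varrho^{1-d/2}J_{d/2-1}(\varrho)$, so we may fix $\varrho_*>0$ with $\mathcal J(\varrho_*)<0$. Put $L=\varrho_*+2$ and $F_0=p^2$. For $1\le i\le d$, let $F_i(x)$ be the mean of $F_{i-1}$ over the segment of length $2L/k$ centered at $x$ and parallel to the $i$th axis. Each $F_i$ is a nonnegative polynomial of degree at most $2n$.

Apply Lemma \ref{lm:poly} on the lines parallel to the axes, with $\tau=L/k$ and a fixed $s$ such that $4sd(2r)^{d-1}\le c_0/2$. Since $n\tau$ is bounded, we obtain a set $E'\subset E$ with $|E'|\ge c_0/2$ on which $F_i\le CF_{i-1}$ for every $i$. In other words, for $x\in E'$ the mean of $p^2$ over $x+[-L/k,L/k]^d$ is at most $Cp(x)^2$.

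Fix $x\in E'$ and let $V(y)=v(x+y/k)/p(x)$. For large $k$,
\[
\Delta V+V=0,\qquad V(0)\ge\tfrac12,\qquad\|V\|_{L^2(B(0,L))}\le C.
\]
Hence $|\nabla V|\le C$ in $B(0,L-1)$. By the mean value formula, $V\le\frac12\mathcal J(\varrho_*)$ at some point of $\partial B(0,\varrho_*)$. There are therefore two balls of a fixed radius in $B(0,L-1)$ on which $V\ge c$ and $V\le-c$, respectively. Since $|w/p(x)|\le e^{-\epsilon k}$, the function $v+w$ has opposite signs on the corresponding two balls in $B(x,L/k)$. It vanishes on every segment joining them. Projecting along the line of centers, we get
\[
\Hd(Z\cap B(x,L/k))\ge ck^{1-d},\qquad x\in E'.
\]
Integration over $E'$ gives $|B(0,L/k)|\,\Hd(Z)\ge ck^{1-d}$, which is the claim.
\end{proof}

\begin{theorem}\label{tm:lower}
For every $\delta>0$, there are $c_\delta,k_\delta>0$ such that $\Hd(Z_u\cap\Omega^\delta)\ge c_\delta k$ for all modes with $k\ge k_\delta$.
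\end{theorem}

\begin{proof}
Otherwise there are modes $u_j$ with $\|u_j\|_\infty=1$, $k_j\to\infty$, and $\Hd(Z_{u_j}\cap\Omega^\delta)/k_j\to0$. Let $\psi$ be a profile for $\Omega_j=\Omega$, $G=\R^d$, and $h_j=1/k_j$, so that $\kappa=1$. Put $m_*=\max_{\partial\Omega}\psi$.

There is $x_0\in\Omega^{\delta/2}$ such that $\psi(x_0)>m_*-\frac34t_0$, where $t_0=t(x_0)$. If $m_*$ is finite, this is Lemma \ref{lm:profile} (iii). If $m_*=-\infty$, it follows from Theorem \ref{tm:doubling} (i) and \eqref{eq:profile}. Choose a real number $m'>m_*$ with $\psi(x_0)>m'-\frac34t_0$, and let $R=t_0/40$. For large $j$, \eqref{eq:profile} provides $x_j\in B(x_0,R)$ with
\[
|u_j(x_j)|\ge2e^{(m'-\frac34t_0)k_j}.
\]

Split $u_j=v_j+w_j$ as in \eqref{eq:split}. By \eqref{eq:profile} and \eqref{eq:reg}, $|w_j|\le e^{m'k_j}$ on $\partial\Omega$ for large $j$. On $B(x_j,R)$ we have $t\ge\frac{19}{20}t_0$. Since $\frac78\cdot\frac{19}{20}>\frac45$, Lemma \ref{lm:decay} gives
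\[
|w_j|\le e^{(m'-\frac45t_0)k_j}\quad\text{in }B(x_j,R).
\]
It follows that $|v_j(x_j)|\ge e^{(m'-\frac34t_0)k_j}$ and that, in this ball,
\[
|v_j|\le2,\qquad|w_j|\le e^{-t_0k_j/20}|v_j(x_j)|.
\]
After division by $v_j(x_j)$, Lemma \ref{lm:local} applies in $B(x_j,R)\subset\Omega^\delta$ with parameters independent of $j$. It gives $\Hd(Z_{u_j}\cap\Omega^\delta)\ge ck_j$, a contradiction.
\end{proof}

\section{The upper bound}\label{sec:upper}

We begin with two local estimates, one in the interior and one at the boundary. They are then summed over a decomposition of Whitney type.

\subsection{The local estimates}

As the zero set of an analytic function, $Z_u$ is contained in countably many smooth hypersurfaces. It thus has a unit normal $\mathbf n$ almost everywhere, and the area formula applies. The first lemma is the usual consequence of Jensen's formula (cf. \cite{DF88,LMNN21}).

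\begin{lemma}\label{lm:jensen}
There are $c_2,C>0$, depending only on $d$, with the following property. Let $B(z,R)\subset\Omega$ and $|u|\le1$ on $B(z,R)$. If $\sup_{B'}|u|\ge e^{-N}$ for every ball $B'\subset B(z,R)$ of radius $c_2R$, then
\[
\Hd(Z_u\cap B(z,c_2R))\le C(1+kR+N)R^{d-1}.
\]
\end{lemma}

\begin{proof}
Let $r=c_1R/10$ and inscribe a regular simplex in $B(z,r/2)$. Choose points $p_0,\dots,p_d$ within $c_2R$ of its vertices such that $|u(p_i)|\ge\frac12e^{-N}$. If $c_2\le c_1/100$ is small enough, every hyperplane is at distance at least $c_2R$ from some $p_i$. By Lemma \ref{lm:hol} and Jensen's formula, each line through $p_i$ contains at most $C(1+kR+N)$ points of $Z_u\cap B(z,r)$. The area formula for the radial projection from $p_i$ gives
\[
\int_{Z_u\cap B(z,r)}\frac{|\mathbf n\cdot(x-p_i)|}{|x-p_i|^d}\,d\Hd(x)\le C(1+kR+N).
\]
The sum of the integrands over $i$ is at least $c_2R(2r)^{-d}$.
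\end{proof}

The second lemma uses the fact that the zero set of a smooth function is controlled by its order of vanishing (cf. \cite{B99}).

\begin{lemma}\label{lm:terminal}
For every $K'>0$, there are $\rho_*,C>0$ such that
\[
\Hd(Z_u\cap B(x,\rho))\le C\rho^{d-1}
\]
whenever $x\in\partial\Omega$, $\rho\le\rho_*$, and $k\rho+N(x,\rho)\le K'$.
\end{lemma}

\begin{proof}
Otherwise, rescaling by $\rho_j\to0$ gives modes $u_j$ of $\Omega_j$ with bounded wavenumbers such that
\[
\sup_{B(0,2)\cap\Omega_j}|u_j|=1,\qquad\sup_{B(0,1)\cap\Omega_j}|u_j|\ge e^{-K'},\qquad\Hd(Z_{u_j}\cap B(0,1))\to\infty.
\]
By \eqref{eq:reg}, they have smooth extensions to $B(0,\frac32)$ which are bounded in every $C^m$. A subsequence converges in $C^\infty$ to a function $u_\infty$. In a half-ball, $u_\infty$ is a nonzero solution of an elliptic problem with constant coefficients, with complementing conditions on the flat boundary. Such solutions are analytic up to the flat boundary \cite{H58}.

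Hence, at each point of $\overline\Omega_\infty\cap\overline B(0,1)$, $u_\infty$ vanishes to some finite order $m\ge0$. Choose linearly independent unit vectors $\omega_1,\dots,\omega_d$ and a small closed ball about this point on which no $\partial_{\omega_i}^mu_\infty$ vanishes. The same holds for $u_j$ when $j$ is large. By Rolle's theorem, each line parallel to $\omega_i$ contains at most $m$ zeros of $u_j$ in this ball. Since $\sum_i|\mathbf n\cdot\omega_i|$ is bounded below, the area formula bounds the measure of $Z_{u_j}$ in the ball uniformly in $j$. A finite covering gives a contradiction.
\end{proof}

\subsection{The boundary cubes}

The remaining argument follows the scheme of \cite{LMNN21}, with Theorem \ref{tm:doubling} in place of the estimates for harmonic functions.

Near a given boundary point, rotate the coordinates so that $\Omega=\{x_d>f(x')\}$ with $|\nabla f|\le1$. For a small closed cube $Q\subset\R^{d-1}$ of side $\ell$, let $\Gamma(Q)$ be the graph of $f$ over $Q$, and let $x_Q\in\Gamma(Q)$ lie over the center of $Q$. Fix a power of two $D\ge16\sqrt d$. With $\rho=D\ell$, define
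\[
T(Q)=\{x:x'\in Q,\ 0<x_d-f(x')\le\ell\},\qquad N(Q)=\sup_{z\in\Gamma(Q)}N(z,\rho).
\]
Both $T(Q)$ and $\Gamma(Q)$ lie in $B(x_Q,\rho/8)$. Define constants depending only on $d$ by
\[
2^{n_0}=64D,\qquad n=19n_0,\qquad J=2^{n(d-1)},\qquad\gamma=\frac1{8J}.
\]
The \emph{children} of $Q$ are the $J$ cubes of side $2^{-n}\ell$ into which it is divided.

\begin{lemma}\label{lm:children}
There is $K\ge1$ such that the following holds for all sufficiently small $Q$, independently of the mode. If $N(Q)<K(1+k\ell)$, then $N(Q')\le2K(1+k\ell)$ for every child $Q'$. If $N(Q)\ge K(1+k\ell)$, then
\[
\frac1J\sum_{Q'}N(Q')\le(1-2\gamma)N(Q).
\]
\end{lemma}

\begin{proof}
Iterate Theorem \ref{tm:doubling} (ii) with $(1+\epsilon)^n=1+\gamma$. For large $K$ and small $\ell$, we get
\begin{equation}\label{eq:mono}
N(z,2^{-i'}\rho)\le(1+\gamma)N(z,2^{-i}\rho)+\gamma K(1+k\ell),\qquad0\le i\le i'\le n.
\end{equation}
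This gives the first assertion. We also require $K\ge C_\delta'$ and $\ell\le\rho_\delta'$ for $\delta=2^{-n}$.

Now let $N=N(Q)\ge K(1+k\ell)$. By \eqref{eq:mono}, every child satisfies $N(Q')\le(1+2\gamma)N$. It suffices to find one child with $N(Q')\le N/2$, because the mean is then at most $(1+2\gamma-\frac1{2J})N=(1-2\gamma)N$.

Suppose that every $\Gamma(Q')$ contains a point $z_{Q'}$ with $N(z_{Q'},2^{-n}\rho)>N/2$. Since $\gamma\le\frac18$, \eqref{eq:mono} gives $N(z_{Q'},2^{-i}\rho)\ge N/3$ for $1\le i\le n$. Put $M^*=M(x_Q,2\rho)$. Summing over $i$, we obtain
\[
M(z_{Q'},2^{-n}\rho)\le M(z_{Q'},\rho)-nN/3\le M^*-nN/3.
\]
Each $z\in\partial\Omega\cap B(x_Q,\ell/2)$ lies in some $\Gamma(Q')$, and then $B(z,2^{-n}\ell/2)\subset B(z_{Q'},2^{-n}\rho)$. Theorem \ref{tm:doubling} (iii), with radius $\ell/2$ and $S=nN/3$, yields
\[
M^*-M(x_Q,\ell/32)\ge nN/9.
\]
On the other hand, \eqref{eq:mono} gives
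\[
M^*-M(x_Q,\ell/32)=\sum_{i=0}^{n_0-1}N(x_Q,2^{-i}\rho)\le2n_0N.
\]
These two inequalities contradict $n=19n_0$.
\end{proof}

\begin{lemma}\label{lm:whitney}
Let $W(Q)=\{x\in T(Q):x_d-f(x')>2^{-n}\ell\}$. For all sufficiently small $Q$,
\[
\Hd(Z_u\cap W(Q))\le C(1+k\ell+N(Q))\ell^{d-1}.
\]
\end{lemma}

\begin{proof}
Put $N^*=1+k\ell+N(Q)$ and $R=2^{-n-1}\ell$. By Theorem \ref{tm:doubling} (ii), $M(x_Q,2\rho)-M(x_Q,\rho/4)\le CN^*$. For $z\in\Omega\cap B(x_Q,\rho/4)$, we have
\[
M(x_Q,\rho/4)\le M(z,\rho/2)\le M(z,\rho)\le M(x_Q,2\rho),
\]
and hence $N(z,\rho/2)\le CN^*$. A fixed number of further applications of Theorem \ref{tm:doubling} (ii), now at $z$, gives
\[
M(z,c_2R)\ge M(x_Q,2\rho)-CN^*.
\]
Every ball of radius $R$ centered in $W(Q)$ lies in $\Omega\cap B(x_Q,\rho/4)$. Therefore Lemma \ref{lm:jensen} applies in it to $e^{-M(x_Q,2\rho)}u$, with $N=CN^*$. Finally, $W(Q)$ is covered by a bounded number of balls of radius $c_2R$ centered in $W(Q)$.
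\end{proof}

\begin{theorem}\label{tm:upper}
There is a constant $C$ such that $\Hd(Z_u)\le Ck$ for all modes.
\end{theorem}

\begin{proof}
The spectrum is discrete, so the positive wavenumbers satisfy $1+k\le Ck$. Fix $K$ as in Lemma \ref{lm:children} and put $K'=D+2K$. Cover a collar of $\partial\Omega$ by finitely many sets $T(Q_0)$, where the cubes $Q_0$ are so small that Lemmas \ref{lm:terminal}--\ref{lm:whitney} apply to all their subcubes. Outside the collar, the desired bound follows from Lemma \ref{lm:jensen} and Theorem \ref{tm:doubling} (i). It remains to consider one cube $Q_0$, of side $\ell_0$. By Theorem \ref{tm:doubling} (i), $N(Q_0)\le Ck$.

Call a cube \emph{terminal} if $k\ell\le1$ and $N(Q)\le2K$. Starting from $Q_0$, divide each nonterminal cube into its children, and stop at the terminal cubes. Every point of $T(Q_0)$ has positive height above the boundary. It thus lies in $T(Q)$ for a terminal cube or in $W(Q)$ for a nonterminal cube of this construction. The terminal cubes have disjoint interiors. By Lemma \ref{lm:terminal}, their total contribution is at most $C\ell_0^{d-1}$.

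A nonterminal cube satisfies $1\le k\ell+N(Q)$. If it also satisfies $N(Q)<K(1+k\ell)$, then $k\ell>1$. Hence Lemma \ref{lm:children} gives, for every nonterminal cube,
\[
\frac1J\sum_{Q'}N(Q')\le(1-2\gamma)N(Q)+4Kk\ell.
\]
Let $\ell_i=2^{-ni}\ell_0$, and let $S_i$ be the sum of $N(Q)\ell_i^{d-1}$ over the nonterminal cubes of generation $i$. Then
\[
S_0\le Ck,\qquad S_{i+1}\le(1-2\gamma)S_i+4Kk\ell_i\ell_0^{d-1},
\]
which implies $\sum_iS_i\le Ck$. By Lemma \ref{lm:whitney}, the nonterminal cubes contribute at most
\[
C\sum_{i\ge0}\big(S_i+k\ell_i\ell_0^{d-1}\big)\le Ck.
\]
This completes the proof of the theorem, and with it the proof of Theorem \ref{tm:main}.
\end{proof}

\section{Conclusion}\label{sec:con}

For a smooth plate with a clamped, simply supported, or free edge, the nodal set of a mode with large wavenumber $k$ has measure comparable to $k$ in every dimension $d\ge2$. The lower bound holds because the Helmholtz part of a mode cannot decay from the boundary as fast as the modified Helmholtz part. The upper bound holds because the doubling index is almost monotone up to the boundary.

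The constants come from compactness arguments and are not explicit. Smoothness of the boundary is used in \eqref{eq:reg}, Theorem \ref{tm:carleman}, and Lemma \ref{lm:terminal}. In particular, plates with corners and general $C^1$ domains are not covered, and it would be of interest to know whether both bounds remain valid for them.

\end{document}
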